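# Uniqueness of Liouville CFT from crossing symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Liouville theory is the only unitary solution of the Virasoro crossing equations with central charge $c>1$ whose primaries have bounded spin, as conjectured by Collier, Kravchuk, Lin and Yin. A single four-point function suffices, and the spin needs to be bounded only for primaries of twist at most $\frac{c-1}{12}+\varepsilon$. The external field is then a scalar of weight at least $\frac{c-1}{32}$. Above this value the spectrum and structure constants are those of the DOZZ formula, and at this value they are its degenerate limit. We assume no regularity of the spectral measure, no degenerate fields in the theory and no modular invariance. Consequently, every other unitary solution contains primaries of arbitrarily large spin whose twist is asymptotically at most $\frac{c-1}{12}$.

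## 1. Introduction

In the bootstrap approach of Belavin, Polyakov and Zamolodchikov [BPZ], a conformal field theory (CFT) in dimension 2 is specified by its central charge $c$, the weights $(h,\bar h)$ of its Virasoro primaries, and their structure constants. The integer $h-\bar h$ is the *spin* of a primary and $2\min(h,\bar h)$ is its *twist*. These data enter the four-point function of a real primary of weights $(\Delta,\bar\Delta)$ through the expansion
$$G(z,w)=\int_\Sigma F_h(z)\,\bar F_{\bar h}(w)\,d\mu(h,\bar h),\qquad \Sigma=\{(h,\bar h)\in[0,\infty)^2:\ h-\bar h\in\mathbb Z\}.\tag{1.1}$$
Here $F$ and $\bar F$ are the conformal blocks whose four external weights equal $\Delta$, respectively $\bar\Delta$. A bar never denotes complex conjugation. The measure $\mu$ records the squares of the structure constants. It is atomic if the spectrum is discrete, and positive if the theory is unitary. Associativity of the operator product is the *crossing equation*
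$$G(z,w)=G(1-z,1-w),\qquad z,w\in(0,1).\tag{1.2}$$
We call *unitary solution* a non-zero positive measure $\mu$ on $\Sigma$ for which $G$ is finite and satisfies (1.2). Since the blocks have non-negative coefficients, (1.2) is equivalent to the usual equation, in which $w$ is the conjugate of $z$.

Write $c=1+6Q^2$, $Q=b+b^{-1}$, $h_c=Q^2/4=\frac{c-1}{24}$, and parametrise weights by momenta, $h(a)=h_c-a^2$. For external weights $\Delta_j=h(a_j)>\frac{c-1}{32}$, the *Liouville measure* is
$$d\mu^{\rm L}=\frac{\Upsilon(\pm2ip)\,dp}{\Upsilon(\frac Q2+ip\pm a_1\pm a_2)\,\Upsilon(\frac Q2+ip\pm a_3\pm a_4)},\qquad h=\bar h=h_c+p^2,\quad p>0.\tag{1.3}$$
A sign $\pm$ in the argument of a special function means the product over both signs. Up to a constant, this density is the product of two structure constants of Dorn–Otto and Zamolodchikov–Zamolodchikov (DOZZ) [DO, ZZ]. For $c>25$, the probabilistic construction of Liouville CFT yields these constants [KRV] and shows that (1.3) solves the crossing equation [GKRV]. Baverez, Guillarmou, Kupiainen, Rhodes and Xie [BGKRX] used this solution to construct the Virasoro modular functor.

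This article is about the converse: does crossing symmetry force the spectrum and the DOZZ formula? Teschner's derivation [Te] obtains the formula after postulating degenerate fields and a regular dependence on the momenta. Collier, Kravchuk, Lin and Yin [CKLY] found numerically that these postulates appear to be unnecessary. With only scalar primaries, their bounds close in on (1.3) when $\Delta>\frac{c-1}{32}$, close in on a Dirac mass when $\Delta=\frac{c-1}{32}$, and exclude smaller $\Delta$. Combining this with an argument from modular invariance, they conjectured that Liouville theory is the only unitary CFT with $c>1$ and bounded spins, up to a topological factor. A formal argument for the scalar case is given in [CMMT, Section 5], and further numerical evidence in [Po]. The statement is still quoted as a belief in [CER].

Our first result proves the conjecture for a single crossing equation, under a much weaker hypothesis.

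**Theorem 1.1.** *Let $c>1$ and $\Delta,\bar\Delta>0$, and let $\mu$ be a unitary solution such that*
$$\text{for some }\varepsilon>0,\text{ the set }\{(h,\bar h)\in\operatorname{supp}\mu:\ \min(h,\bar h)\le h_c+\varepsilon\}\text{ is bounded.}\tag{H}$$
*Then $\Delta=\bar\Delta\ge\frac{c-1}{32}$. If $\Delta>\frac{c-1}{32}$, then $\mu$ is a multiple of $\mu^{\rm L}$. If $\Delta=\frac{c-1}{32}$, then $\mu$ is a multiple of the Dirac mass at $(h_c,h_c)$.*

The Dirac mass is the limit of suitable multiples of $\mu^{\rm L}$ as $\Delta\downarrow\frac{c-1}{32}$.

Next, consider a family of scalar primaries of weights $\Delta_i>\frac{c-1}{32}$, where weights may be repeated. Their four-point functions $G_{ijkl}$ are given by absolutely convergent expansions (1.1), with external weights $(\Delta_i,\Delta_j,\Delta_k,\Delta_l)$ at $(0,z,1,\infty)$ and complex Radon measures $\mu_{ijkl}$. Crossing reads $G_{ijkl}(z,w)=G_{kjil}(1-z,1-w)$. Unitarity means that for each bounded Borel set $E$, the matrix $\mu_{ijkl}(E)$, with rows $(i,j)$ and columns $(l,k)$, is positive semi-definite. Our second result determines all these functions.

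**Theorem 1.2.** *Let $c>1$. Assume that the family $(\mu_{ijkl})$ is unitary and crossing symmetric, and that each $\mu_{iiii}$ satisfies* (H). *Then $\mu_{ijkl}=\lambda_{ijkl}\,\mu^{\rm L}_{ijkl}$ for constants $\lambda_{ijkl}=\lambda_{kjil}$.*

The constants account for the normalisation of the fields and for the topological factor. In [CKLY], uniqueness is also conjectured for scalar solutions without unitarity. We prove that variant only under a growth condition (Proposition 4.1).

The proofs rest on the following mechanism. Since spins are integers, $G$ is invariant under the Dehn twist that takes $z$ around $0$. We apply this twist $n$ times to the expansion of $G$ around $z=1$. As $n\to\infty$, a block of the crossed channel with weight $h_c+P^2$ becomes a *single* block of the direct channel, with weight $h_c+p^2$ where $p=P/2n$. It comes with an explicit factor $\chi(ip)$, and $\chi(ip)\chi(-ip)$ is exactly the density (1.3). Hence $\mu$, divided by this factor, is a scaling limit of the measure in the crossed channel. Such a limit cannot charge a hyperbola of non-zero spin, and on the diagonal it must be Lebesgue measure. To pass to the limit we need a sharp bound on the growth of $\mu$, which we deduce from (H) and positivity in the light-cone limit.

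The analytic input is the fusion formula of Ponsot and Teschner [PT]. This formula and the convergence of the blocks are proved in [GRSS] for $c>25$ and a range of external weights; see also [BGKRX]. We need them for all $c>1$ and with uniform bounds, so the appendices contain direct proofs. The kernel is Ruijsenaars' hypergeometric function [Ro], whose plane wave asymptotics for real $b$ are due to him [Ru]. The light-cone behaviour of the blocks was derived from the kernel in [Ku, CGMP]. The observation that a logarithm cannot be matched at bounded spin goes back to [FKPS, KZ].

**Applications.** Theorem 1.1 constrains every other unitary theory.

**Corollary 1.3.** *Let $c>1$ and $\Delta,\bar\Delta>0$. Let $\mu$ be a unitary solution other than those of Theorem 1.1, for instance one containing the identity or a primary of non-zero spin. Then $\operatorname{supp}\mu$ contains a sequence along which $|h-\bar h|\to\infty$ and $\limsup 2\min(h,\bar h)\le\frac{c-1}{12}$.*

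Pal, Qiao and Rychkov [PQR] proved that twists accumulate at $\frac{c-1}{12}$ in the full spectrum, assuming modular invariance, a vacuum and a twist gap. Corollary 1.3 gives an upper bound rather than an accumulation point, but it holds inside the operator product of each primary with itself, and needs none of these assumptions.

The value $\frac{c-1}{12}$ cannot be lowered in general. For $c=25$ and $\Delta=\bar\Delta=\frac{15}{16}$, the recursion of [Za] gives $F_h=(16q)^{h-1}(z(1-z))^{-7/8}\theta_3(q)^{-3}$, where $q$ is the elliptic nome. Expanding $\theta_3^3$ shows that $G=(z(1-z)w(1-w))^{-7/8}$ comes from an atomic unitary solution with $h,\bar h\ge h_c=1$.

## 2. Conformal blocks and the fusion kernel

In this section $b$ is any complex number with $\operatorname{Re}b>0$. The letters $C,\delta$ denote positive constants which may change from line to line.

### 2.1. Notations

Let $\Lambda=b\mathbb N+b^{-1}\mathbb N$, with $0\in\mathbb N$. The double gamma function $\Gamma_b=\Gamma_{1/b}$ has no zeros, and its poles are the points of $-\Lambda$, counted with multiplicity. We set
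$$\Upsilon(x)=\frac1{\Gamma_b(x)\Gamma_b(Q-x)},\qquad S(x)=\frac{\Gamma_b(x)}{\Gamma_b(Q-x)},\qquad \gamma(x)=\frac{\Gamma_b(x)}{\Gamma_b(x+b)}=\frac{b^{\frac12-bx}\Gamma(bx)}{\sqrt{2\pi}},$$
and $[x]=2\sin\pi bx$. Then $S(x+b)=[x]S(x)$, $\gamma(x)\gamma(b^{-1}-x)=1/[x]$, and $S(x)\sim1/(2\pi x)$ at $0$. As $\operatorname{Im}x\to\pm\infty$ in a vertical strip, locally uniformly in $b$, one has [Ba, Ra]
$$\begin{aligned}S(\tfrac Q2+x)&=e^{\mp i\pi(x^2/2+\sigma_b)}\big(1+O(e^{-\delta|x|})\big),\\ \log\Gamma_b(\tfrac Q2+x)&=-\tfrac12x^2\log x+\tfrac34x^2+O(\log|x|),\end{aligned}\tag{2.1}$$
where $\sigma_b$ is a constant. In particular $|S(\frac Q2+x)|\asymp e^{\pi\operatorname{Re}x\,|\operatorname{Im}x|}$.

### 2.2. Four-point conformal blocks

The block with weights $\Delta_j=h(a_j)$ at $(0,z,1,\infty)$ is
$$F^{1234}_h(z)=z^{h-\Delta_1-\Delta_2}\sum_{n\ge0}\beta_n^{1234}(h)\,z^n,\qquad\beta_0=1.$$
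The coefficient $\beta_n$ is the inverse Shapovalov form at level $n$, evaluated on the three-point vectors of $(\Delta_1,\Delta_2)$ and $(\Delta_4,\Delta_3)$. We use four standard algebraic facts.

- **(B1)** $\beta_n$ is polynomial in the $\Delta_j$ and rational in $(c,h)$, with poles only at $h=h(a)$, $2a\in Q+\Lambda$.
- **(B2)** For $c>1$, $h>0$ and real $\Delta_j$, the Shapovalov form is positive. Hence $\beta_n^{1221}\ge0$ and $|\beta_n^{1234}|^2\le\beta_n^{1221}\beta_n^{4334}$.
- **(B3)** For $c>1$, $\Delta_1=\Delta_2$ and $\Delta_3=\Delta_4$, the singularity at $h=0$ is removable, and $F_0$ is the vacuum block.
- **(B4)** If all $a_j=Q/4$, then $F_{h_c}(z)=(z(1-z))^{-Q^2/8}$, a free field correlator.

We normalise the blocks of the direct and crossed channels by
$$f_h(z)=z^{\Delta_1+\Delta_2-h_c}F_h^{1234}(z),\qquad f^\times_h(z)=z^{\Delta_1+\Delta_2-h_c}F_h^{3214}(1-z).$$
For real $p$ we write $h_p=h(ip)=h_c+p^2$. Let $z(\tau)$ be the modular lambda function on the upper half-plane $\mathbb H$, and $q=e^{i\pi\tau}$.

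**Proposition 2.1 (Convergence).** *Away from the poles in* (B1), *the series $f_{h(a)}$ converges for $|z|<1$. It extends to a holomorphic function of $\tau\in\mathbb H$ and of the parameters. For $a$ in a vertical strip and at a fixed distance from these poles, locally uniformly in $(b,a_j,\tau)$,*
$$|16^{a^2}f_{h(a)}|\le Ce^{-\delta|a|^2},\qquad f_{h(a)}(z)=z^{-a^2}\big(1+O(|z|e^{C|a|^2})\big)\quad\text{for }|z|\le\tfrac12.\tag{2.2}$$
*In the case* (B3), *$f_h$ is also holomorphic at $h=0$.*

The proof is given in Appendix A.

### 2.3. The fusion kernel

Set
$$\begin{aligned}u&=(a_1-a_2,\ -a_1-a_2,\ a_4+a_3,\ a_4-a_3),\\ v&=(\tfrac Q2+a_2-a_4+t,\ \tfrac Q2+a_2-a_4-t,\ \tfrac Q2+a,\ \tfrac Q2-a),\end{aligned}$$
and
$$J(t,a)=\int\prod_{i=1}^4S(s+u_i)S(v_i-s)\,\frac{ds}i,\qquad m(a)=\frac{\prod_{i=1}^4\Gamma_b(\frac Q2\pm a-u_i)}{\Gamma_b(\pm2a)}.\tag{2.3}$$
The contour runs upwards and is vertical at infinity. It has the poles $-u_i-\Lambda$ on its left and the poles $v_j+\Lambda$ on its right. Since $\sum(u_i+v_i)=2Q$, the integrand decays like $e^{-2\pi\operatorname{Re}Q|s|}$.

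The function $J$ is even in $t$ and in $a$. It is singular only when the contour is pinched, and $J/\prod_{i,j}\Gamma_b(u_i+v_j)$ is holomorphic in all variables [Ru]. For $t,a$ in vertical strips and at a fixed distance from the singularities, the contour can be taken to be a vertical line together with a bounded number of small loops. Thus (2.1) gives, locally uniformly in $(b,a_j)$,
$$|J(t,a)|\le Ce^{C(|t|+|a|)},\qquad|m(a)|\le C\,|16^{a^2}|\,e^{C|a|}.\tag{2.4}$$

**Proposition 2.2 (Fusion formula).** *Assume that the four numbers $|\operatorname{Re}u_i|$ are less than $\operatorname{Re}Q/2$. There is a meromorphic function $\mathsf n$ such that*
$$\Phi_t(z):=\int_{\mathbb R}m(ip)J(t,ip)f_{h_p}(z)\,dp=\mathsf n(t)\,f^\times_{h(t)}(z).\tag{2.5}$$

The proof is given in Appendix B. We shall not need the value of $\mathsf n$.

## 3. Asymptotics of the blocks in the crossed channel

In this section, we describe $f^\times_h(z)$ for small $z$. From now until the appendices, $c>1$ and the external weights are real. We call a weight *heavy*, *critical* or *light* according as it is larger than, equal to, or smaller than $\frac{c-1}{32}=h(Q/4)$.

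We write $z=e^{-T}$. We take $|z|$ small enough that, by (2.2), $p\mapsto f_{h_p}(z)$ has Gaussian decay in a strip around $\mathbb R$.

### 3.1. Large internal weights

Define
$$\chi(a)=m(a)S(-2a)\prod_iS(\tfrac Q2+a+u_i)=\frac{\Gamma_b(\frac Q2+a\pm a_1\pm a_2)\,\Gamma_b(\frac Q2+a\pm a_3\pm a_4)}{\Gamma_b(2a)\Gamma_b(Q+2a)}.\tag{3.1}$$
Then $d\mu^{\rm L}=\chi(ip)\chi(-ip)\,dp$. For heavy weights, $\chi$ is holomorphic with Gaussian decay in a strip around $i\mathbb R$. Its only zero there is a simple zero at $0$.

**Lemma 3.1 (Plane wave asymptotics).** *Let the $\Delta_j$ be heavy. There are $P_0\ge1$ and a continuous non-vanishing function $N$ such that, for $P\ge P_0$,*
$$f^\times_{h_P}(z)=N(P)\int_{\mathbb R}\big(\chi(ip)e^{-2\pi iPp}+R_P(p)\big)f_{h_p}(z)\,dp,\tag{3.2}$$
*where $R_P$ is holomorphic and $O(e^{-\delta P})$ in a fixed strip around $\mathbb R$. Moreover,*
$$|f^\times_{h_P}(e^{-T})|\asymp|N(P)|\,P^{-2}\qquad\text{for }P^2\le T\le4P^2.\tag{3.3}$$

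*Proof.* Put $d=a_2-a_4$, so that $|\operatorname{Re}d|<Q/2$, and put $x=d-s$. Take $t=iP$ and $a$ in a thin strip around $i\mathbb R$. If $|\operatorname{Im}a|>P/2$, then $mJ$, $\chi(a)$ and $\chi(-a)$ are smaller than any exponential in $P$, by (2.4). So assume $|\operatorname{Im}a|\le P/2$. By (2.1), the two factors containing $t$ satisfy
$$S(\tfrac Q2+x\pm iP)=e^{2\pi Px}\big(1+O(e^{-\delta P})\big)\qquad\text{for }|\operatorname{Im}s|\le2P/3.$$

Move the contour to $\operatorname{Re}s=Q/2+\delta$. Keep indentations of bounded length near the heights $P$ and $-P$, so as not to cross the poles depending on $t$. Only the poles $s=v_3$ and $s=v_4$ are crossed. By (3.1), their contribution to $mJ$ is
$$e^{2\pi P(d-Q/2)}\big(\chi(a)e^{-2\pi Pa}+\chi(-a)e^{2\pi Pa}+O(e^{-\delta P})\big).$$

On the new line we have $-Q<\operatorname{Re}x=\operatorname{Re}d-Q/2-\delta<0$. There (2.1) bounds the integrand by
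$$Ce^{C|a|}\exp\big(2\pi P\operatorname{Re}x-2\pi(Q+\operatorname{Re}x)|\operatorname{Im}s|\big).$$
On the indentations it is at most $Ce^{C|a|-2\pi QP}$. The remaining integral is therefore absorbed in the error term. By evenness, $\Phi_{iP}(z)$ is $2e^{2\pi P(d-Q/2)}$ times an integral of the form appearing in (3.2).

By (2.2) and the expansion $\chi(ip)=\chi'(0)ip+O(p^2)$, that integral equals
$$\chi'(0)\,\pi^{3/2}\,P\,T^{-3/2}e^{-\pi^2P^2/T}+O(T^{-3/2})+O(e^{-\delta P}).$$
For large $P$ and $P^2\le T\le4P^2$, its modulus is comparable to $P^{-2}$. Hence $\mathsf n(iP)\neq0$, and both claims follow from (2.5). $\square$

### 3.2. Bounded internal weights

**Lemma 3.2.** *Let the $\Delta_j$ be heavy, and let $h$ range over a compact interval of $[h_c,\infty)$, or of $[0,\infty)$ if the $\Delta_j$ are equal. Then*
$$f^\times_h(z)=\int_{\mathbb R}K_h(p)f_{h_p}(z)\,dp,$$
*where $K_h$ is even, holomorphic and uniformly bounded in a strip around $\mathbb R$, and $K_h(0)=0$.*

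*Proof.* By the proof of Lemma 3.1, $\mathsf n\not\equiv0$. The function $f_h^\times$ is holomorphic in $h$ near the interval. Apply Cauchy's formula on a surrounding contour that avoids the zeros of $\mathsf n$ and the poles of $J$ in $t$, and insert (2.5). The properties of $K_h$ follow from (2.4) and $m(0)=0$. $\square$

Now let the four external weights equal $\Delta=h(\alpha)>0$. Take all $a_j=\alpha\in[0,Q/2)\cup i\mathbb R$ and put $\kappa=2\alpha-Q/2$. The critical case is $\kappa=0$, and the light case is $0<\kappa<Q/2$. Set
$$\omega(z)=T^{-3/2}\ \text{ (heavy)},\qquad\omega(z)=1\ \text{ (critical)},\qquad\omega(z)=Tz^{-\kappa^2}\ \text{ (light)}.$$

**Lemma 3.3 (Light-cone asymptotics).** *The following hold as $z\downarrow0$.*

1. *$f_h^\times(z)=O(\omega(z))$, uniformly for $h$ in bounded subsets of $[0,\infty)$.*
2. *If $\rho$ is a non-zero positive measure on $[0,\infty)$ and $\eta>0$, then $\int f^\times_h(z)\,d\rho(h)$ is not $O(z^\eta)$.*
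3. *$f_h^\times(z)/\omega(z)$ has a positive limit if $\Delta$ is critical and $h\ge h_c$, or if $\Delta$ is light and $h>0$.*

*Proof.* Since $f_h^\times>0$, in 2) we may assume that $\rho$ is finite and compactly supported.

*Heavy case.* Claim 1) follows from Lemma 3.2 and (2.2). With $K=\int K_h\,d\rho$ we have
$$\int f^\times_h\,d\rho=\int K(p)e^{-Tp^2}dp+O(e^{-T}).$$
Suppose that this decays exponentially in $T$. By Watson's lemma, all Taylor coefficients of the even analytic function $K$ vanish at $0$. Then $K=0$ and $\int f_h^\times d\rho=0$, which is absurd. This proves 2).

For the other cases, move the contour in (2.3) across the pole $s=2\alpha$. This gives $J=J_1+J_2$, where $J_1$ is the new integral and
$$m(a)J_2=S(2\alpha)^2\,S(Q+2\kappa)\,S(-\kappa\pm t)\,\frac{\Gamma_b(\frac Q2\pm a)^2\,\Gamma_b(-\kappa\pm a)^2}{\Gamma_b(\pm2a)}.\tag{3.4}$$
Here
$$m(a)=\frac{\Gamma_b(\frac Q2\pm a)^2\,\Gamma_b(Q+\kappa\pm a)\,\Gamma_b(-\kappa\pm a)}{\Gamma_b(\pm2a)}.$$

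*Critical case.* Let $\kappa\uparrow0$ in (2.5), with $t$ generic or $t\in i\mathbb R\setminus\{0\}$. The contour of $J_1$ is not pinched. The function $m(ip)$ stays bounded and converges, for $p\ne0$, to a function holomorphic near $\mathbb R$.

The factor $S(Q+2\kappa)$ has a simple zero at $\kappa=0$. So near $p=0$, the expression (3.4) is a regular non-vanishing function times $|\kappa|p^2/(p^2+\kappa^2)^2$. The latter tends to $\frac\pi2$ times the Dirac mass at $0$. In the limit we get
$$\mathsf n(t)f^\times_{h(t)}=A\,S(\pm t)f_{h_c}+\int m(ip)J_1(t,ip)f_{h_p}\,dp,\qquad A\ne0.$$
The right side tends to $A\,S(\pm t)\neq0$ as $z\to0$. Hence $\mathsf n(t)\ne0$, and 3) holds for $h>h_c$. For $h=h_c$, it follows from (B4).

Cauchy's formula, used as in Lemma 3.2, now gives $f_h^\times=r(h)f_{h_c}+\int K_hf_{h_p}dp$ for bounded $h\geq0$. Here $r$ is continuous, and $K_h$ is even, holomorphic and bounded in a strip. This proves 1). Claim 2) follows as in the heavy case, since exponential decay first forces $\int r\,d\rho=0$.

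*Light case.* Put $\hat\Phi_t=h(t)\Phi_t/\Gamma_b(-\kappa\pm t)$. Near $t=Q/2$, the singular part of $J$ comes from the residue at $s=Q/2-t$, namely
$$S(\tfrac Q2-t)^2\,S(2t)\,S(\tfrac Q2-t\pm2\alpha)\,S(t\pm a).$$
It has a simple pole at $t=Q/2$. Therefore $\hat\Phi_t$ is holomorphic near the strip $|\operatorname{Re}t|\le Q/2$. Since $S(\frac Q2\pm a)=1$, the kernel of $\hat\Phi_{Q/2}$ is a non-zero constant times
$$\frac{\Gamma_b(2\alpha)}{\Gamma_b(Q-2\alpha)^2\,\Gamma_b(Q+2\alpha)}\,m(a).\tag{3.5}$$

Continue $\hat\Phi_t$ to complex $\kappa$ near $[0,Q/2)$, deforming the $a$-contour so that it separates $\kappa-\Lambda$ from $-\kappa+\Lambda$. The result is still proportional to $f^\times_{h(t)}$. It is meromorphic in $\kappa$, with possible poles only where $2\kappa\in\Lambda$.

These poles do not occur. Indeed, the leading Laurent coefficient at such a pole comes from residues at the pinching points. It therefore lies in a finite dimensional space of functions of $z$ that does not depend on $t$. It is also a multiple of $f^\times_{h(t)}$. The functions $f^\times_h$, $h>0$, are linearly independent, so this coefficient vanishes for all but finitely many $h>0$, hence identically.

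Fix $\kappa_0\in(0,Q/2)$, and let $\kappa$ lie on a small circle around $\kappa_0$ avoiding $\frac12\Lambda$. Move the contour across the double poles $a=\kappa$ and $a=-\kappa$, into the strip $|\operatorname{Re}a|\le\kappa_0-\delta$. By (2.2), locally uniformly in $t$,
$$z^{\kappa^2}\hat\Phi_t(z)=r_1(t)\,T+r_0(t)+O(e^{-\delta T}).$$
By the maximum principle, $r_0$ and $r_1$ extend holomorphically to the disc, and the expansion holds at $\kappa_0$.

The double pole comes from (3.4) alone. Up to a non-zero constant,
$$r_1(t)=\kappa\,h(t)\,\frac{\Gamma_b(\frac Q2+\kappa)^4\,\Gamma_b(Q+2\kappa)}{\Gamma_b(2\kappa)\,\Gamma_b(Q+\kappa\pm t)},$$
which is non-zero when $h(t)>0$. The residue of (3.5) at $a=\kappa$ is non-zero, so $r_0(Q/2)\ne0$. Thus the continuous factor relating $\hat\Phi_t$ to $f^\times_{h(t)}$ does not vanish for $h(t)\ge0$. This gives 1) and 3). It also shows that $f_h^\times(z)\to\infty$ for every $h\ge0$, so 2) follows from Fatou's lemma. $\square$

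## 4. Action of large Dehn twists on the crossing equation

In this section, we prove the rigidity statement on which both theorems rest. Positivity plays no role here.

We fix two quadruples of heavy weights, and put a bar on the objects attached to the second. We use the coordinates $(h,\bar h)=(h_P,h_{\bar P})$ on $[h_c,\infty)^2$, and set $N=\bar N=1$ on $[0,P_0)$. Let $P_j=2^jP_0$, $I_0=[0,P_0)$ and $I_j=[P_{j-1},P_j)$ for $j\geq1$.

A complex Radon measure $\mu^\times$ on $[h_c,\infty)^2$ is called *tempered* if $M=|N(P)\bar N(\bar P)|\,|\mu^\times|$ satisfies
$$M(I_j\times I_k)\le C\,\frac{\min(P_j,P_k)^2}{\max(P_j,P_k)}\qquad\text{for all }j,k\ge0.\tag{4.1}$$
Summing over $j$ and $k$ gives
$$M([0,R]^2)\le CR\quad(R\ge1),\qquad\int e^{-\delta\min(P,\bar P)}\,dM<\infty.\tag{4.2}$$

We shall use that an absolutely convergent block expansion determines its measure. Indeed, suppose that the expansion with measure $\sigma$ vanishes for small $z,w$. By injectivity of the Laplace transform, the sum over $(n,\bar n)\in\mathbb N^2$ of the translates of $\beta_n\bar\beta_{\bar n}\sigma$ by $(n,\bar n)$ vanishes. By induction on $k$, $\sigma$ vanishes on $\{h+\bar h<k\}$.

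**Proposition 4.1 (Rigidity).** *Let $\mu$ be a complex Radon measure on $\Sigma$ with an absolutely convergent block expansion, and let $\mu^\times$ be tempered. Assume that, for small $z,w>0$,*
$$\int f_h(z)\bar f_{\bar h}(w)\,d\mu=\int f^\times_h(z)\bar f^\times_{\bar h}(w)\,d\mu^\times.\tag{4.3}$$

1. *The measure $\mu$ is carried by $\{h=\bar h>h_c\}$.*
2. *If $\mu^\times$ is carried by the diagonal, then $d\mu=\lambda\,\chi(ip)\bar\chi(-ip)\,dp$ for a constant $\lambda$.*

*Proof.* **Step 1: twisting $n$ times.** The main term of (3.2) is the Fourier transform of a Schwartz function. Hence $f^\times_{h_P}(z)/N(P)$ decays rapidly in $P$, locally uniformly in $\log z$. Both sides of (4.3) therefore extend holomorphically in $(\log z,\log w)$, for small $|z|$ and $|w|$. Call this function $\mathcal G$. Since $h-\bar h\in\mathbb Z$ on $\Sigma$,
$$\mathcal G(z,w)=\mathcal G(e^{2\pi in}z,\,e^{-2\pi in}w)\qquad\text{for all }n\ge1.$$

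We evaluate the right side in the crossed channel, using $f_{h_p}(e^{2\pi in}z)=e^{2\pi inp^2}f_{h_p}(z)$. For a Schwartz function $A$, completing the square gives
$$\int A(p)e^{2\pi inp^2-2\pi iPp}\,dp=\frac{e^{\frac{i\pi}4-\frac{i\pi P^2}{2n}}}{\sqrt{2n}}A_n\Big(\frac P{2n}\Big),\qquad A_n=e^{i\partial_p^2/8\pi n}A.$$
Here $A_n\to A$ in the Schwartz space, and $\|A_n\|_\infty\le C\|\hat A\|_{L^1}$.

Apply this to $A(p)=\chi(ip)f_{h_p}(z)$. Apply it also, with $P$ replaced by $0$ in the exponent, to $R_P(p)f_{h_p}(z)$ and to $K_h(p)f_{h_p}(z)$. Lemmas 3.1 and 3.2 then give, uniformly in $P\ge0$ and $n\ge1$,
$$f^\times_{h_P}(e^{2\pi in}z)=\frac{N(P)}{\sqrt{2n}}\Big(e^{\frac{i\pi}4-\frac{i\pi P^2}{2n}}A_n\Big(\frac P{2n}\Big)+O(e^{-\delta P})\Big).$$
The same holds for $\bar f^\times(e^{-2\pi in}w)$, with the opposite phase and with $\bar A(p)=\bar\chi(-ip)\bar f_{h_p}(w)$.

Let $\nu_n$ be the image of the measure
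$$\frac1{2n}\,e^{-i\pi(P^2-\bar P^2)/2n}\,N(P)\bar N(\bar P)\,\mu^\times\tag{4.4}$$
under $(P,\bar P)\mapsto(p,\bar p)=(P,\bar P)/2n$. By (4.2),
$$\mathcal G(z,w)=\int A_n(p)\bar A_n(\bar p)\,d\nu_n+O(1/n),\qquad|\nu_n|([0,R]^2)\le CR\quad(R\geq1).$$

**Step 2: the scaling limit.** The sequence $(\nu_n)$ is vaguely relatively compact, and every limit point $\nu$ satisfies $\mathcal G=\int A(p)\bar A(\bar p)\,d\nu$. By uniqueness of block expansions,
$$\mu=\chi(ip)\,\bar\chi(-i\bar p)\,\nu.\tag{4.5}$$
The prefactor vanishes exactly on the axes. So $\mu$ is carried by the open quadrant $p,\bar p>0$. On this quadrant $\nu$ is determined by $\mu$, and the whole sequence $\nu_n$ converges vaguely to $\nu$ there.

**Step 3: there is no spin.** Suppose that 1) fails. Then $|\nu|(E)=\eta>0$ for some compact subset $E$ of the open quadrant, contained in a hyperbola $p^2-\bar p^2=s$ with $s\ne0$. Choose $R\ge1$ with $E\subset(0,R)^2$, and fix $k\ge1$.

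The dilates $jE$, $k<j\le2k$, lie on distinct hyperbolas. So $E$ has an open neighbourhood $U\subset(0,R)^2$ whose dilates $jU$, $k<j\le2k$, are disjoint. Total variation is lower semicontinuous on open sets, so $|\nu_n|(U)\ge\eta/2$ for all large $n$. This means that $M(2nU)\ge n\eta$. Applying this with $jn$ in place of $n$, we get for large $n$
$$k^2n\eta\le\sum_{j=k+1}^{2k}M(2jnU)\le M([0,4knR]^2)\le4CknR.$$
As $k$ is arbitrary, this is a contradiction.

**Step 4: the diagonal.** If $\mu^\times$ is carried by the diagonal, the phase in (4.4) equals $1$. Then $\nu_{kn}(\varphi)=k^{-1}\nu_n(\varphi(\cdot/k))$ for test functions $\varphi$ on the open quadrant. Letting $n\to\infty$ gives $\nu(\varphi)=k^{-1}\nu(\varphi(\cdot/k))$ for all integers $k\ge1$. This extends to positive rationals, and by continuity to all $k>0$.

On the diagonal, $p^{-1}\nu$ is therefore invariant under dilations. So $\nu=\lambda\,dp$, and (4.5) gives 2). $\square$

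## 5. Classification of the unitary solutions

### 5.1. The light-cone bound

Let $\mu$ be a unitary solution. By (B2) all blocks are positive, and
$$f_h(z)\le(2z)^{h-h_c}f_h(\tfrac12)\qquad\text{for }z\le\tfrac12.\tag{5.1}$$
The crossing equation takes the two equivalent forms
$$\mathcal G(z,w):=\int f_h(z)\bar f_{\bar h}(w)\,d\mu=\int f^\times_h(z)\bar f^\times_{\bar h}(w)\,d\mu,\tag{5.2}$$
$$\int f_h(z)\bar f^\times_{\bar h}(w)\,d\mu=\int f^\times_h(z)\bar f_{\bar h}(w)\,d\mu.\tag{5.3}$$
Note that $\bar f^\times_{\bar h}(\frac12)=\bar f_{\bar h}(\frac12)$.

**Lemma 5.1 (Light-cone bound).** *Under* (H), *one has $\mathcal G(z,\frac12)=O(\omega(z))$ and $\mathcal G(\frac12,w)=O(\bar\omega(w))$ as $z,w\downarrow0$.*

*Proof.* By symmetry it suffices to treat $L(z)=\mathcal G(z,\frac12)$. By (5.2) and Lemma 3.3(2), $L$ is not $O(z^{\varepsilon/2})$. By (5.1), $\mu$ must then charge $\{h<h_c+\varepsilon/2\}$, and so $L(z)\ge\delta z^{\varepsilon/2}$. Consequently the region $h>h_c+\varepsilon$ contributes $o(L(z))$ to the direct expansion of $L$.

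Suppose that $L(z_n)/\omega(z_n)\to\infty$ along a sequence $z_n\to0$. Let $\rho_n$ be the image under $(h,\bar h)\mapsto\bar h$ of the measure
$$L(z_n)^{-1}\,\mathbf 1_{\{h\le h_c+\varepsilon\}}\,f_h(z_n)\,\mu.$$
By (H) these measures are carried by a fixed compact set, and $\int\bar f_{\bar h}(\frac12)\,d\rho_n\to1$. So a subsequence converges weakly to a positive measure $\rho\neq0$.

Fix $w\le\frac12$, and split the right side of (5.3) at $\bar h=h_c+\varepsilon$. By (H) and Lemma 3.3(1), the lower part is $O(\omega(z_n))$. By (5.1), the upper part is at most $(2w)^\varepsilon L(z_n)$. Divide by $L(z_n)$ and let $n\to\infty$ to obtain
$$\int\bar f^\times_{\bar h}(w)\,d\rho\le(2w)^\varepsilon.$$
This contradicts Lemma 3.3(2). $\square$

### 5.2. Proof of Theorem 1.1

**Light weights.** Suppose that $\Delta$ is light. By Lemma 5.1, $L(z)=O(Tz^{-\kappa^2})$. By positivity, $h\ge h_c-\kappa^2>0$ almost everywhere. Then (5.1) improves the bound to $L(z)=O(z^{-\kappa^2})$. On the other hand, Fatou's lemma and Lemma 3.3(3), applied in the crossed channel, give $\liminf L(z)/(Tz^{-\kappa^2})>0$. This is a contradiction.

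So neither $\Delta$ nor $\bar\Delta$ is light. By Lemma 5.1 and positivity, $\mu$ is carried by $[h_c,\infty)^2$.

**Critical weights.** Suppose that one of the weights is critical, say $\Delta$. If $\bar\Delta$ is heavy, then $\mathcal G(\frac12,w)\to0$, so $\mu$ has no atom at $(h_c,h_c)$. If $\bar\Delta$ is critical, such an atom solves (1.2) by (B4), and we subtract it. In both cases it remains to show that a positive solution on $[h_c,\infty)^2\cap\Sigma$ without this atom vanishes.

Let $z\to0$ in (5.2). On the left only $h=h_c$ survives. Then $\bar h\ge h_c+1$, since spins are integers, and so the limit is $O(w)$ as $w\to0$. On the right, Fatou's lemma bounds the limit from below by $\int r(h)\bar f^\times_{\bar h}(w)\,d\mu$, where $r>0$ is the limit in Lemma 3.3(3). By Lemma 3.3(2), $\mu=0$.

**Heavy weights.** Suppose that both weights are heavy. Since $h,\bar h\ge h_c$, the function $\mathcal G$ is non-decreasing in each variable. Lemma 5.1 gives
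$$\mathcal G(e^{-P_j^2},e^{-P_k^2})\le C\max(P_j,P_k)^{-3}.$$
For $P\in I_j$ we have $f^\times_{h_P}(e^{-P_j^2})\ge\delta|N(P)|P_j^{-2}$. This is (3.3) if $j\ge1$, and it follows from positivity and continuity if $j=0$. The crossed expansion in (5.2) therefore gives
$$M(I_j\times I_k)\le CP_j^2P_k^2\,\mathcal G(e^{-P_j^2},e^{-P_k^2}).\tag{5.4}$$
Hence $\mu$ is tempered.

Apply Proposition 4.1 with $\mu^\times=\mu$. Part 1) shows that $\mu$ is carried by the diagonal. Part 2) then gives $d\mu=\lambda\chi(ip)\bar\chi(-ip)\,dp$ with $\lambda\ne0$.

It remains to see that $\Delta=\bar\Delta$. The density is real, and the conjugate of $\chi(ip)$ is $\chi(-ip)$. So the meromorphic function
$$\varrho(a)=\frac{\chi(a)}{\bar\chi(a)}=\frac{\Gamma_b(\frac Q2+a\pm2\alpha)^2}{\Gamma_b(\frac Q2+a\pm2\bar\alpha)^2}$$
is proportional to $\varrho(-a)$. It has no zeros or poles in $\operatorname{Re}a\ge0$, hence none at all. Comparing the rightmost poles of the numerator and the denominator gives $\alpha^2=\bar\alpha^2$. Thus $\Delta=\bar\Delta$ and $\mu=\lambda\mu^{\rm L}$. $\square$

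**Remark 5.2.** The measures (1.3) do solve the crossing equations. For $0<b<1$ and $0<a_j<Q/4$, this is proved in [GKRV]; see also [BGKRX, Appendix B]. By (2.2), (2.4) and (3.1), both sides are holomorphic in $(b,a_j)$ on the domain of Proposition 2.2. The identity therefore extends to all $c>1$ and all heavy weights.

### 5.3. Proof of Theorem 1.2

Let $N^{ijkl}$ be the function of Lemma 3.1 attached to the crossed block $F^{ijkl}_h(1-z)$. We use it to define temperedness of $\mu_{ijkl}$. By (B2) and (3.3), $|N^{ijkl}|^2\le C|N^{ijji}N^{lkkl}|$. Unitarity and the Cauchy–Schwarz inequality then give, for Borel sets $E\subset[h_c,\infty)^2$ contained in the diagonal,
$$\Big(\int_E|N^{ijkl}|^2\,d|\mu_{ijkl}|\Big)^2\le C\int_E|N^{ijji}|^2\,d\mu_{ijji}\int_E|N^{lkkl}|^2\,d\mu_{lkkl}.\tag{5.5}$$
Unitarity also shows that $\mu_{ijkl}$ is absolutely continuous with respect to $\mu_{ijji}$.

By Section 5.2, each $\mu_{iiii}$ is a tempered multiple of $\mu^{\rm L}$. Hence $\mu_{iijj}$ is diagonal and tempered, and $|\mu_{iijj}|\le Cp^2dp$. Proposition 4.1, with $\mu^\times=\mu_{iijj}$, shows that $\mu_{jiij}$ is a multiple of $\mu^{\rm L}$.

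The bound on $|\mu_{iijj}|$ and (2.2) give $\int f_h(e^{-T})^2\,d\mu_{iijj}=O(T^{-3/2})$. The crossed expansion of this function has positive blocks and the positive measure $\mu_{jiij}$. So (5.4), applied to the diagonal boxes, shows that $\mu_{jiij}$ is tempered.

By (5.5), every $\mu_{ijkl}$ is now diagonal and tempered. Proposition 4.1, with $\mu^\times=\mu_{kjil}$, gives $\mu_{ijkl}=\lambda_{ijkl}\mu^{\rm L}_{ijkl}$. Finally $\lambda_{ijkl}=\lambda_{kjil}$ by Remark 5.2. $\square$

## Appendix A. The BPZ equation and convergence of the blocks

Put $\ell(a)=bQ/2-ba$, and let $\phi$ be the level two degenerate field of weight $-\frac12-\frac34b^2$. For generic $a$, consider the five-point block
$$\Psi_a(y,z)=\langle a_4|V_3(1)\phi(y)V_2(z)|a_1\rangle=z^{h(a)-\Delta_1-\Delta_2}y^{\ell(a)}(1+\cdots).$$
The momentum is $a$ between $V_2$ and $\phi$, and $a+b/2$ between $\phi$ and $V_3$. This is a formal series in $y$ and $z/y$, and it solves the BPZ equation [BPZ].

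Let $\wp$ have periods $1,\tau$. Put $z=z(\tau)$ and $y=\frac{\wp(x)-\wp(\tau/2)}{\wp(1/2)-\wp(\tau/2)}$. By [FLNO, (2.9)–(2.14) and (3.2)], after a half-period translation, a substitution $\Psi=g\psi$ turns the BPZ equation into
$$\partial_x^2\psi+4\pi ib^2\partial_\tau\psi=V\psi,\qquad V=\sum_{j=1}^4\big(4b^2a_j^2-\tfrac14\big)\wp(x-\omega_j).\tag{A.1}$$
Here $(\omega_j)=(\frac\tau2,\frac{1+\tau}2,\frac12,0)$. The factor $g$ is $(y(y-1)(y-z))^{\frac14+\frac{b^2}2}\theta_1(x|\tau)^{b^2}$ times powers of theta constants.

Set $X=e^{2\pi ix}$ and $Y=q/X$. The strip $0<\operatorname{Im}x<\frac12\operatorname{Im}\tau$ corresponds to $|X|,|Y|<1$. There $y=-4X(1+\cdots)$, $z=16XY(1+\cdots)$, and $g$ is a monomial times an invertible power series in $X,Y$.

**Lemma A.1 (Continuation in $x$).** *Let $V$ be holomorphic and bounded on $D\times B$, where $D$ is an $x$-disc centred at $x_0$ and $B$ is a disc in $\tau$ or in $q$. Bounded holomorphic Cauchy data on $\{x_0\}\times B$ determine a unique solution of* (A.1) *on $D\times B$. On $D\times B'$, with $B'$ a smaller concentric disc, it is bounded by $C$ times the data. The constant depends only on $b$, the radii and $\sup|V|$.*

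*Proof.* Integrate twice in $x$ and iterate. By Cauchy's estimates, the $n$-th term is at most $(Cn)^n/(2n)!$ times the data. $\square$

Consequently, a solution on the strip extends to the universal cover of $\{(x,\tau):x\notin\frac12(\mathbb Z+\tau\mathbb Z)\}$. The extension map is continuous for locally uniform convergence.

**Lemma A.2 (Floquet solutions).** *One has $\Psi_a=16^{-a^2}e^{C_1+C_2a}g\,\psi_a$, where*
$$\psi_a=q^{e_0-a^2}X^{-ba}U_a(X,Y),\qquad U_a(0,0)=1,$$
*and the complex constants $C_1,C_2,e_0$ do not depend on $a$. In each vertical strip, $U_a$ has finitely many poles in $a$. At a fixed distance from them,*
$$|U_a(X,Y)|\le e^{C/r}\qquad\text{for }|X|,|Y|\le e^{-r},\ r>0.\tag{A.2}$$
*For real $b$, all poles are real and none lies in $(-\frac Q2,\frac1{2b})$.*

*Proof.* The form of $\psi_a$ is read off from the leading terms. By the Fourier expansion of $\wp$, $V$ is a constant $V_0=-4\pi^2b^2e_0$ plus a sum of terms $\zeta/(1-\zeta)^2$ with bounded coefficients. Here $\zeta$ is, up to sign, a monomial in $X,Y$, and there are boundedly many terms of each degree. Writing $U_a=\sum U_{jk}X^jY^k$, equation (A.1) becomes
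$$d_{jk}U_{jk}=-\frac1{4\pi^2}\big((V-V_0)U_a\big)_{jk},\qquad d_{jk}=(j-k)^2-2ba(j-k)+b^2k.$$
Since $\operatorname{Re}b>0$ and $\operatorname{Re}b^{-1}>0$, we have $\operatorname{Re}(d_{jk}/b)\ge\delta(j+k)-C$ in a vertical strip. So only finitely many $d_{jk}$ vanish there, and $|d_{jk}|\ge\delta(j+k)$ away from their zeros. For real $b$, solving $d_{jk}=0$ gives the last claim.

Let $W$ be the series of $V-V_0$ with its coefficients replaced by their moduli. The recursion shows that $U_a$ is majorised by $\exp\big(C\int_0^1W(sX,sY)\,ds/s\big)$. At $X=Y=e^{-r}$, the exponent is at most $C\sum_{n\geq1}n^{-1}(e^{rn}-1)^{-1}\le C/r$. $\square$

The next formulas are well known at the formal level; see for instance [LN]. Set
$$\mathsf C(a,a';a'')=\frac{\gamma(b^{-1}-2a)\,\gamma(2a')}{\gamma(\frac1{2b}-a+a'\pm a'')},$$
and, for $\eta\in\{+,-\}$,
$$\Theta_a^{3,\eta}=\sum_{\sigma=\pm}\mathsf C(\eta a_3,\sigma a;a_4)\Psi_{\sigma a},\qquad\Theta_a^{2,\eta}=\sum_{\sigma=\pm}\mathsf C(\eta a_2,\sigma a;a_1)\Psi_{-\sigma a-b/2}.$$

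**Lemma A.3 (Connection formulas).** *For generic parameters, $(1-y)^{-\ell(\eta a_3)}\Theta^{3,\eta}_a$ is holomorphic at $y=1$, and $(y-z)^{-\ell(\eta a_2)}\Theta_a^{2,\eta}$ is holomorphic at $y=z$. Their values at these points are $F_{h(a)}(z)$, with $a_3$, respectively $a_2$, shifted by $\eta b/2$.*

*Proof.* At leading order in $z$, the functions $\Psi_a$ and $\Psi_{-a}$ are hypergeometric, and the first claim is Gauss's connection formula.

By the Ward identities, each higher coefficient is obtained from the leading one by a polynomial in the operators $\sum_\xi(\xi^{1-k}\partial_\xi+(1-k)\Delta_\xi\xi^{-k})$. The sum runs over $y$ and the position $x_3$ of $V_3$, and the polynomial is the same for $a$ and $-a$. These operators preserve the functions of the form $(x_3-y)^{\ell(\eta a_3)}\varphi$ with $\varphi$ holomorphic. They act on $\varphi|_{y=x_3}$ as the Ward operators of one primary of weight $h(a_3+\eta b/2)$. This proves the claim coefficient by coefficient.

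By Lemmas A.1 and A.2, the series in $z$ converges uniformly along a loop around $y=1$ for small $z$. By the maximum principle it converges inside the loop. The claim extends to all $\tau$ by analytic continuation. The second claim follows from the symmetry $y\mapsto z/y$, which exchanges $(a_1,a_2)$ with $(a_4,a_3)$. $\square$

*Proof of Proposition 2.1.* By Lemma A.3, for generic parameters the four-point block is a Cauchy integral of $\Theta^{3,+}_a$ around $y=1$. So $(16q)^{a^2}f_{h(a)}$ is holomorphic in $|q|<1$. By Stirling's formula, the coefficients $\mathsf C$ are $e^{O(|a|)}$ for large $\operatorname{Im}a$. Lemmas A.1 and A.2 then give the first bound in (2.2), with the Gaussian coming from $q^{-a^2}$.

For each $b$, the excluded values of $a_3$, and of $a$ in a vertical strip, form discrete sets. By (B1), (B3) and the maximum principle, they are removable wherever the coefficients $\beta_n$ are regular. The second bound follows from the first by applying Schwarz's lemma to $z^{a^2}f_{h(a)}(z)-1$ on $|z|\le\frac12$. $\square$

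## Appendix B. Proof of the fusion formula

Shift relations coming from a degenerate field are the usual way to compute the kernel once its existence is granted; see [Eb]. We use them to show that the integral (2.5) is a block of the crossed channel. Until the last step, $b$ is real and close to $1$, and the $a_j$ and $t$ are generic and close to $0$.

For $j\in\{2,3\}$, let $K^{j,\eta}(a)$ be $m(a)J(t,a)$ with $a_j$ replaced by $a_j+\eta b/2$. Define
$$k^{3,\eta}(a)=\frac{K^{3,\eta}(a)\,\gamma(2a)}{\gamma(\frac1{2b}-\eta a_3+a\pm a_4)},\qquad k^{2,\eta}(a)=\frac{K^{2,\eta}(a+\frac b2)\,\gamma(-2a-b)}{\gamma(\frac1{2b}-\eta a_2-a-\frac b2\pm a_1)}.$$

**Lemma B.1 (Contiguous relations).** *With $B_\eta=2\cos2\pi b(a_2+\eta a_3)+2\cos2\pi bt$,*
$$[2a_3]\,k^{2,-}=k^{3,+}-k^{3,-},\qquad[2a_3]\,k^{2,+}=B_-k^{3,+}-B_+k^{3,-}.\tag{B.1}$$

*Proof.* Keep $u_1,u_2$ and the $v_j$ of Section 2.3, and replace $u_3,u_4$ by $u_\eta=a_4-\frac b2+\eta a_3$. Let $m_0$ be the resulting function $m$. Let $\langle\varphi\rangle$ be the resulting integral (2.3) with an extra factor $\varphi(s)$. Put $v'=v_4-b$ and
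$$D(a)=\frac{m_0(a)\,\gamma(2a)}{\prod_\eta\gamma(v_3+u_\eta)[v_3+u_\eta]}.$$
Translate $s$ by $\eta b/2$ in $K^{2,\eta}$. The functional equations of Section 2.1 give
$$k^{3,\eta}=D\,[v_3+u_{-\eta}]\,\big\langle[s+u_\eta]\big\rangle,\qquad k^{2,-}=D\,\big\langle[v_3-s]\big\rangle,$$
$$k^{2,+}=D\,[v'+u_1][v'+u_2]\,\Big\langle\frac{[s+u_+][s+u_-]}{[v'-s]}\Big\rangle.$$
Every linear combination $\varphi$ of $e^{i\pi bs}$ and $e^{-i\pi bs}$ satisfies
$$[2a_3]\,\varphi(s)=\varphi(-u_-)[s+u_+]-\varphi(-u_+)[s+u_-].\tag{B.2}$$
Taking $\varphi=[v_3-s]$ gives the first relation.

For the second, let
$$R(s)=[s+u_1][s+u_2][s+u_+][s+u_-]-[v_1-s][v_2-s][v_3-s][v'-s].$$
The two terms of $\langle R/[v'-s]\rangle$ are convergent integrals which differ by the translation $s\mapsto s+b$. So this integral vanishes.

The eight constants in $R$ add up to $2/b$. Hence the terms in $e^{4\pi ibs}$ and $e^{-4\pi ibs}$ cancel. The numerator of
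$$\varphi(s)=\frac{[v'+u_1][v'+u_2][s+u_+][s+u_-]-R(s)}{[v'-s]}$$
vanishes at $s=v'$, so $\varphi$ is of the type in (B.2). We have $k^{2,+}=D\langle\varphi\rangle$ and
$$\varphi(-u_\eta)=[v_1+u_\eta][v_2+u_\eta][v_3+u_\eta]=B_\eta[v_3+u_\eta].$$
The second relation follows from (B.2). $\square$

**Lemma B.2 (Solutions of exponential growth).** *Let $b>0$ and $a\notin\mathbb R$. Let $\psi$ solve* (A.1) *on the strip, with $\psi(x+1,\tau)=e^{-2\pi iba}\psi(x,\tau)$. Assume that $|\psi(\xi+\frac{iT}4,iT)|\le e^{CT}$ for $\xi\in[0,1]$ and $T\ge1$. Then $\psi$ is a finite linear combination of the $\psi_{a+k/b}$, $k\in\mathbb Z$.*

*Proof.* Let $\varphi(T)=(\varphi_k(T))_k$ be the coefficients of $\psi(\xi+\frac{iT}4,iT)$ in the basis $e^{-2\pi i(ba+k)\xi}$. On this line $V-V_0=O(e^{-\pi T/2})$. So (A.1) reads
$$\varphi_k'=\lambda_k\varphi_k+\epsilon_k,\qquad\|\epsilon\|_{\ell^2}\le Ce^{-\pi T/2}\|\varphi\|_{\ell^2},\qquad\lambda_k=\pi k^2/b^2+O(|k|+1).$$
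Suppose that $\|\varphi\|=O(e^{AT})$. The finitely many components with $\operatorname{Re}\lambda_k\le A-1$ are $O(e^{(A-1)T})$, by integration from $T=1$. The others satisfy
$$\varphi_k(T)=c_ke^{\lambda_kT}-\int_T^\infty e^{\lambda_k(T-T')}\epsilon_k(T')\,dT'.$$
The integrals have $\ell^2$ norm $O(e^{(A-\pi/2)T})$, and $c_k=0$ if $\operatorname{Re}\lambda_k>A$.

The solution $\psi_{a+k/b}$ is the $k$-th mode $e^{\lambda_kT}$, up to a relative error $O(e^{-\pi T/2})$. So subtracting finitely many of these solutions lowers $A$ by $1$. Repeat until $A<\min_k\operatorname{Re}\lambda_k$. Then all $c_k$ vanish, and $\sup_{T'\ge T}e^{-AT'}\|\varphi(T')\|$ is at most $Ce^{-\pi T/2}$ times itself. Hence $\varphi=0$ for large $T$, and the remaining solution vanishes identically. $\square$

*Proof of Proposition 2.2.* **Step 1: four solutions.** Define
$$\Xi^{j,\eta}=\frac1{2\gamma(b^{-1}-2\eta a_j)}\int_{i\mathbb R}K^{j,\eta}(a)\,\Theta_a^{j,\eta}\,da.$$
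These integrals converge by (2.4) and Lemmas A.1 and A.2. By evenness of $K^{j,\eta}$,
$$\Xi^{3,\eta}=\int_{i\mathbb R}k^{3,\eta}\Psi_a\,da,\qquad\Xi^{2,\eta}=\int_{-b/2+i\mathbb R}k^{2,\eta}\Psi_a\,da.$$

In the strip $-b/2\le\operatorname{Re}a\le0$, the function $\Psi_a$ is holomorphic. So is $k^{3,\eta}$. Indeed, the poles of $\gamma(2a)$ are cancelled by $1/\Gamma_b(2a)$. The only other possible poles come from $\Gamma_b(\frac1{2b}-\eta a_3+a\pm a_4)$, and they are cancelled by the denominator of $k^{3,\eta}$. By (B.1) we may shift the second contour to $i\mathbb R$. Thus the $\Xi^{j,\eta}$ also satisfy the relations (B.1).

**Step 2: monodromy.** By Lemma A.3, $\Xi^{3,\eta}$ has multiplier $e^{2\pi i\ell(\eta a_3)}$ around $y=1$, and $\Xi^{2,\eta}$ has multiplier $e^{2\pi i\ell(\eta a_2)}$ around $y=z$. In terms of $(\Xi^{3,+},\Xi^{3,-})$, the first monodromy is diagonal, and the second has eigenvectors $(1,-1)$ and $(B_-,-B_+)$.

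Put $\vartheta_j=2\pi ba_j$, so that $B_--B_+=4\sin\vartheta_2\sin\vartheta_3$. The product of the two matrices has determinant $e^{4\pi ibQ}$ and trace
$$e^{2\pi ibQ}\,\frac{2B_-\cos(\vartheta_2+\vartheta_3)-2B_+\cos(\vartheta_2-\vartheta_3)}{B_--B_+}=-2e^{2\pi ibQ}\cos2\pi bt.$$
Its eigenvalues are $e^{2\pi i\ell(\sigma t-b/2)}$, $\sigma=\pm$. Hence $\Xi^{2,-}=\Xi_++\Xi_-$, where $\Xi_\sigma$ is a combination of the $\Xi^{3,\eta}$ with multiplier $e^{2\pi i\ell(\sigma t-b/2)}$ along a loop around $[z,1]$.

**Step 3: growth in the crossed channel.** Write $\Xi_\sigma=g\psi$. By (2.4), $\psi$ is an integral of the $\psi_{ip}$ against a density bounded by $Ce^{C|p|}$. Let $r\downarrow0$, $|\tau-ir|\le\delta r^2$ and $|x-\frac{1+\tau}4|\le\delta r$. Then (A.2) gives
$$|\psi|\le e^{C/r}\int e^{C|p|-rp^2}\,dp\le e^{C'/r}.$$

The crossing symmetry $(y,z)\mapsto(1-y,1-z)$, $a_1\leftrightarrow a_3$, acts on (A.1) by
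$$x'=-x/\tau,\qquad\tau'=-1/\tau,\qquad\psi'=\text{const}\cdot\tau^{1/2}e^{-i\pi b^2x^2/\tau}\psi.$$
Indeed, this transformation preserves the form of (A.1), and two gauge factors leading to the same equation differ by a constant.

With $T=1/r$, we obtain $|\psi'|\le e^{CT}$ on a bidisc of fixed size around $(\frac{iT-1}4,iT)$. The potential is uniformly bounded near the horizontal line through this point. So Lemma A.1 propagates the bound over a full period of that line.

By Lemma B.2, $\Xi_\sigma$ is a finite combination of the crossed five-point blocks with parameters $\sigma t-b/2+k/b$. Now take the coefficient of $(y-z)^{\ell(-a_2)}$ in $\Xi^{2,-}$, using Lemma A.3 in both channels. For the momenta $(a_1,a_2-\frac b2,a_3,a_4)$, we find that $\Phi_t$ is a finite combination of the $f^\times_{h(t+k/b)}$, $k\in\mathbb Z$.

**Step 4: duality and continuation.** Take $b^2\notin\mathbb Q$, and generic four-point momenta close to $(0,-\frac12,0,0)$. The blocks and the kernel are invariant under $b\mapsto1/b$, and Step 3 applies to both values. So $\Phi_t$ is also a finite combination of the $f^\times_{h(t+kb)}$.

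For generic $t$, the blocks in these two families have pairwise distinct multipliers around $z=1$, apart from the common member $k=0$. Hence $\Phi_t$ is a multiple of $f^\times_{h(t)}$, that is,
$$\Phi_t(z)f^\times_{h(t)}(z')=\Phi_t(z')f^\times_{h(t)}(z).$$
By (2.2) and (2.4), both sides are meromorphic in $(b,a_j,t)$ on the connected domain of the proposition. The identity therefore holds on the whole domain. $\square$

## References

[Ba] E. W. Barnes, *The theory of the double gamma function*, Phil. Trans. Roy. Soc. A 196 (1901).

[BGKRX] G. Baverez, C. Guillarmou, A. Kupiainen, R. Rhodes, Y. Xie, *Virasoro conformal blocks and modular functor from Liouville CFT*, arXiv:2610.03540.

[BPZ] A. Belavin, A. Polyakov, A. Zamolodchikov, *Infinite conformal symmetry in two-dimensional quantum field theory*, Nucl. Phys. B 241 (1984).

[CER] S. Collier, L. Eberhardt, V. A. Rodriguez, *Liouville theory on arbitrary surfaces and Virasoro crossing kernels*, arXiv:2612.03690.

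[CGMP] S. Collier, Y. Gobeil, H. Maxfield, E. Perlmutter, *Quantum Regge trajectories and the Virasoro analytic bootstrap*, JHEP 05 (2019) 212.

[CKLY] S. Collier, P. Kravchuk, Y.-H. Lin, X. Yin, *Bootstrapping the spectral function: on the uniqueness of Liouville and the universality of BTZ*, arXiv:1702.00423.

[CMMT] S. Collier, A. Maloney, H. Maxfield, I. Tsiares, *Universal dynamics of heavy operators in CFT$_2$*, arXiv:1912.00222.

[DO] H. Dorn, H.-J. Otto, *Two- and three-point functions in Liouville theory*, Nucl. Phys. B 429 (1994).

[Eb] L. Eberhardt, *Notes on crossing transformations of Virasoro conformal blocks*, arXiv:2309.11540.

[FKPS] A. L. Fitzpatrick, J. Kaplan, D. Poland, D. Simmons-Duffin, *The analytic bootstrap and AdS superhorizon locality*, JHEP 12 (2013) 004.

[FLNO] V. Fateev, A. Litvinov, A. Neveu, E. Onofri, *Differential equation for four-point correlation function in Liouville field theory and elliptic four-point conformal blocks*, arXiv:0902.1331.

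[GKRV] C. Guillarmou, A. Kupiainen, R. Rhodes, V. Vargas, *Conformal bootstrap in Liouville theory*, Acta Math. 233 (2024).

[GRSS] P. Ghosal, G. Remy, X. Sun, Y. Sun, *Analyticity and symmetry of Virasoro conformal blocks via Liouville CFT*, preprint.

[KRV] A. Kupiainen, R. Rhodes, V. Vargas, *Integrability of Liouville theory: proof of the DOZZ formula*, Ann. of Math. 191 (2020).

[Ku] Y. Kusuki, *Light cone bootstrap in general 2D CFTs and entanglement from light cone singularity*, arXiv:1810.01335.

[KZ] Z. Komargodski, A. Zhiboedov, *Convexity and liberation at large spin*, JHEP 11 (2013) 140.

[LN] O. Lisovyy, A. Naidiuk, *Perturbative connection formulas for Heun equations*, arXiv:2208.01604.

[Po] D. Poland, *virasoro_blocks: software for the 2d bootstrap*, arXiv:2610.39106.

[PQR] S. Pal, J. Qiao, S. Rychkov, *Twist accumulation in conformal field theory. A rigorous approach to the lightcone bootstrap*, arXiv:2212.04893.

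[PT] B. Ponsot, J. Teschner, *Liouville bootstrap via harmonic analysis on a noncompact quantum group*, arXiv:hep-th/9911110.

[Ra] E. Rains, *Limits of elliptic hypergeometric integrals*, Ramanujan J. 18 (2009).

[Ro] J. Roussillon, *The Virasoro fusion kernel and Ruijsenaars' hypergeometric function*, arXiv:2006.16101.

[Ru] S. Ruijsenaars, *A generalized hypergeometric function satisfying four analytic difference equations of Askey–Wilson type*, Comm. Math. Phys. 206 (1999); Part II, Comm. Math. Phys. 243 (2003).

[Te] J. Teschner, *On the Liouville three-point function*, Phys. Lett. B 363 (1995).

[Za] Al. Zamolodchikov, *Conformal symmetry in two-dimensional space: recursion representation of conformal block*, Theor. Math. Phys. 73 (1987).

[ZZ] A. Zamolodchikov, Al. Zamolodchikov, *Conformal bootstrap in Liouville field theory*, Nucl. Phys. B 477 (1996).
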